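# Hilbert's tenth problem for three quadrics, and single equations in nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether three quadratic equations have a common integer solution. The same holds for one quadratic and one cubic equation. By a theorem of Siegel, one quadratic equation is decidable.

We then determine whether a single equation is decidable in every free nilpotent group of finite rank, with two exceptions. In class 2 it is decidable in every rank, because an equation is solvable whenever it is solvable in all finite quotients. It is undecidable in class at least 4 and rank at least 2, and in class 3 and rank at least 4. The same classification holds for nilpotent groups with full rank presentations, and hence for random nilpotent groups. We also show that the endomorphism problem for free nilpotent groups of large rank is decidable exactly in class at most 2, and that single equations in $\mathbb Z\wr\mathbb Z$ are undecidable.

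## 1. Introduction

Let $N_{c,r}$ be the free nilpotent group of class $c$ and rank $r$. An *equation* over a group $G$ is an expression $w(X_1,\dots,X_n)=1$, where $w$ is a word in unknowns and elements of $G$.

Garreta, Miasnikov and Ovchinnikov [6] proved that *systems* of equations are undecidable in nilpotent groups of class at least 2 with a full rank presentation of deficiency at least 2. They conjectured the same for every finitely generated nilpotent group that is not virtually abelian. The conjecture now follows from their reduction [7] and the negative solution of Hilbert's tenth problem for rings of integers [1, 10].

The older problem of deciding a *single* equation has remained open in small class. In a fixed nilpotent group, one equation amounts to a bounded number of Diophantine equations of bounded degree. This leads to a basic question about Hilbert's tenth problem itself: how many equations of low degree are needed for undecidability?

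### Previous results

**Over the integers.** One quadratic equation is decidable (Siegel [18]). One quartic equation is undecidable, by Matiyasevich's theorem [12] and Skolem's reduction. The case of one cubic equation is open [8].

Some fixed number of quadratic equations is also undecidable. The explicit bounds known to me come from universal equations, such as those of Jones [9], which use 58 unknowns in degree 4, or 100 arithmetic operations. For example, Del Pia, Dey and Molinaro [3] prove that integer feasibility of one quadratic inequality together with linear inequalities is in NP. They contrast this with undecidability for 3424 quadratic and 58 linear inequalities.

**Single equations in nilpotent groups.** The following is known; see [5] for a survey.

* Roman'kov [15] proved undecidability in $N_{c,r}$ for $c\ge 9$ and $r\ge2$. He also proved that the endomorphism problem is undecidable for $c\ge9$ and large $r$.
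* Repin and Truss [19] proved undecidability in $N_{3,r}$ for sufficiently large $r$. Their method of encoding polynomials by commutators, applied to one quartic, also covers $c\ge5$ and $r\ge 2$.
* Equations in one unknown are decidable in class 2 (Repin [14]).
* Duchin, Liang and Shapiro [5] proved decidability in class 2 when the commutator subgroup has rank one, and Levine [11] extended this to finite extensions. The only nonabelian free nilpotent group covered is $N_{2,2}$.
* Some groups of class 2 have undecidable single equations (Roman'kov [16]).

### New results

**Theorem A.** *Given $P\in\mathbb Z[x_1,\dots,x_n]$, one can compute a system $\Sigma(x,y)$ with integer coefficients such that, for all $x\in\mathbb Z^n$,*
$$P(x)=0\iff \Sigma(x,y)\text{ has an integer solution }y .$$
*The system can be chosen to consist of any one of the following:*

1. *three quadratic equations;*
2. *three quadratic inequalities and two linear inequalities;*
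3. *one quadratic equation and one cubic equation.*

*Hence integer solvability is undecidable for each of these kinds of system, even with a fixed number of unknowns. Every recursively enumerable subset of $\mathbb Z^n$ is a projection of the set of integer points on an intersection of three quadrics.*

Say that a nilpotent group has *type $(c,r)$* if it contains $N_{c,r}$ as a subgroup of finite index. Torsion is allowed. By [6, Theorem 4.2], a full rank presentation of deficiency $r\ge2$ in the variety of nilpotent groups of class at most $c$ defines a group of type $(c,r)$. By [6, Theorem 5.1], random presentations in the few-relators model have full rank asymptotically almost surely. The next theorem therefore applies to all these groups.

**Theorem B.** *Let $G$ have type $(c,r)$, with $c,r\ge2$.*

1. *If $c=2$, an equation over $G$ is solvable if and only if it is solvable in every finite quotient of $G$. In particular, single equations in $G$ are decidable.*
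2. *If $c\ge3$, this local–global principle fails.*
3. *If $c\ge4$, or if $c=3$ and $r\ge4$, single equations in $G$ are undecidable.*

For free nilpotent groups, the new cases are class 2 in every rank $r\ge3$, and classes 3 and 4 below the "sufficiently large" rank. **I do not settle decidability for the types $(3,2)$ and $(3,3)$, nor for two quadratic equations.**

Part 3 follows from a general criterion.

**Theorem C.** *Let $G$ be a finitely generated nilpotent or metabelian group. Suppose $G$ maps onto $\mathbb Z^d\rtimes_A\mathbb Z$, where $A$ is unipotent and either $(A-I)^3\ne0$ or $\operatorname{rank}(A-I)^2\ge3$. Then single equations in $G$ are undecidable.*

One example is the nilpotent group $\mathbb Z^4\rtimes\mathbb Z$ given by one Jordan block, which has Hirsch length 5. Another is $\mathbb Z\wr\mathbb Z$, which maps onto it. Systems in $\mathbb Z\wr\mathbb Z$ were known to be undecidable [4], while the case of a single equation is recorded as open in [20].

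The *endomorphism problem* for $G$ asks, given $u,g\in G$, whether some endomorphism of $G$ sends $u$ to $g$. We replace Roman'kov's bound $c\ge9$ by the optimal one.

**Theorem D.** *The endomorphism problem in $N_{c,r}$ is decidable for $c\le2$ and every $r$. For every $c\ge3$ it is undecidable for all sufficiently large $r$.*

## 2. Three quadratic equations

The proof has two steps. First we pack any number of quadratic equations into the digits of one equation, which is quadratic except for the powers of a parameter $\lambda$. Digit packing is a classical device in this subject; here the same equation also forces the digits to be small. Then we observe that two orthogonal null vectors of a Lorentzian form are proportional. Three quadratic equations can therefore perform arbitrarily many multiplications by $\lambda$, and one of the three can also serve as the packed equation.

### 2.1. Packing

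Following Skolem, introduce an unknown for each intermediate product in $P$. This gives integral quadratic forms $q_0,\dots,q_{k-1}$, with $k\ge1$, such that
$$P(x)=0\iff \exists x'\ \ q_0(1,x,x')=\dots=q_{k-1}(1,x,x')=0. \tag{1}$$
All unknowns range over $\mathbb Z$. Write
$$z=(z_1,z_2,x,x',s_1,s_2,s_3,s_4)\in\mathbb Z^d,$$
where $z_1$ is the homogenizing coordinate. We regard the $q_i$ as forms in $z$ that do not involve $z_2,s_1,\dots,s_4$.

Let $|z|$ be the Euclidean norm. Choose an integer $C\ge1$ such that $|q_i(z)|\le C|z|^2$ on $\mathbb R^d$ for all $i$, and put $L=3C$.

**Lemma 1.** *Let $z\in\mathbb Z^d$ have $z_1=1$. Put $m=z_2$ and $\lambda=Lm$. Then*
$$L^2(1+\lambda^2)^{2k}\bigl(|z|^2-4m^2\bigr)+\sum_{i=0}^{k-1}\lambda^{2i}q_i(z)=0 \tag{2}$$
*if and only if $|z|^2=4m^2$ and $q_0(z)=\dots=q_{k-1}(z)=0$.*

*Proof.* One direction is immediate. Assume (2), and put $\delta=|z|^2-4m^2$. Since $\sum_{i<k}\lambda^{2i}\le(1+\lambda^2)^{2k-1}$ and $L^2\ge2C$, we obtain
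$$(1+\lambda^2)\,|\delta|\le\tfrac12|z|^2. \tag{3}$$
In particular $\delta\le\frac12|z|^2$, so $|z|^2\le8m^2$. As $z_1=1$, this gives $m\ne0$. Substituting into (3),
$$|\delta|\le\frac{4m^2}{1+L^2m^2}<1 .$$
Since $\delta$ is an integer, $\delta=0$. Now (2) reads $\sum_i\lambda^{2i}q_i(z)=0$, and
$$|q_i(z)|\le4Cm^2<\lambda^2 .$$
Reduction modulo $\lambda^2$ gives $q_0(z)=0$. Divide by $\lambda^2$ and repeat. ∎

### 2.2. A Lorentzian form

Put $q_i=0$ for $k\le i\le2k$. For $u=(u^{(0)},\dots,u^{(2k)})\in(\mathbb R^d)^{2k+1}$, define
$$S(u)=\sum_{i=0}^{2k}\left(L^2\binom{2k}{i}|u^{(i)}|^2+q_i(u^{(i)})\right),\qquad
\sigma(u)=2L\sum_{j=0}^k\binom kj u^{(2j)}_2,$$
and
$$F(u)=S(u)-\sigma(u)^2 .$$
These forms have integer coefficients. The form $S$ is positive definite because $L^2>C$. The binomial theorem gives, for all $z$ and $\lambda$,
$$F(z,\lambda z,\dots,\lambda^{2k}z)=L^2(1+\lambda^2)^{2k}\bigl(|z|^2-4z_2^2\bigr)+\sum_{i=0}^{k-1}\lambda^{2i}q_i(z). \tag{4}$$

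**Lemma 2.** *If $U\ne0$ and $F(U)=F(U')=F(U+U')=0$, then $U'=\lambda U$ for some real $\lambda$.*

*Proof.* The three equations say that $F$ vanishes on the span of $U$ and $U'$. Since $\sigma(U)^2=S(U)>0$, we may put $\lambda=\sigma(U')/\sigma(U)$. The vector $W=U'-\lambda U$ satisfies $\sigma(W)=0$ and $F(W)=0$. Hence $S(W)=0$, and so $W=0$. ∎

### 2.3. Proof of Theorem A

**Part 1.** Take unknown vectors $z^{(0)},\dots,z^{(2k+1)}\in\mathbb Z^d$. Eliminate two of their coordinates by the substitutions
$$z^{(0)}_1=1,\qquad z^{(1)}_1=Lz^{(0)}_2. \tag{5}$$
Put
$$U=(z^{(0)},\dots,z^{(2k)}),\qquad U'=(z^{(1)},\dots,z^{(2k+1)}).$$
The required system is
$$F(U)=0,\qquad F(U')=0,\qquad F(U+U')=0. \tag{6}$$
Here $x$ is the corresponding block of coordinates of $z=z^{(0)}$, and $y$ consists of all the other unknowns.

Suppose (6) has an integer solution. By (5), $U\ne0$. Lemma 2 gives $U'=\lambda U$, that is, $z^{(i)}=\lambda^iz$ for all $i$. Comparing the first coordinates of $z^{(0)}$ and $z^{(1)}$ gives $\lambda=Lz_2$. By (4), the equation $F(U)=0$ is now (2). Lemma 1 and (1) give $P(x)=0$.

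Conversely, suppose $P(x)=0$, and choose $x'$ as in (1). Choose $m>0$ with $3m^2\ge1+|x|^2+|x'|^2$. By Lagrange's four-square theorem there are $s_1,\dots,s_4$ such that
$$z=(1,m,x,x',s_1,\dots,s_4)$$
satisfies $|z|^2=4m^2$. Put $\lambda=Lm$ and $z^{(i)}=\lambda^iz$. Then (5) holds, $F(U)=0$ by (4), and $U'=\lambda U$. So (6) holds.

**Part 2.** With the same notation, use
$$\sigma(U)\ge0,\quad\sigma(U')\ge0,\quad F(U)\le0,\quad F(U')\le0,\quad F(U+U')\ge0 .$$
The solution just constructed satisfies these inequalities. Conversely, for the norm $\|u\|=\sqrt{S(u)}$ they imply
$$\sigma(U)+\sigma(U')\le\|U+U'\|\le\|U\|+\|U'\|\le\sigma(U)+\sigma(U').$$
Equality holds throughout, which gives (6).

**Part 3.** Write $q_h(z)=\ell_h\bigl((z_iz_j)_{i,j}\bigr)$ with integral linear forms $\ell_h$. Set $z_1=1$ and introduce unknowns $v$ and $Y=(y_{ij})_{1\le i,j\le d}$. Consider
$$v=|z|^2,\qquad \sum_{i,j}y_{ij}^2-2\sum_{i,j}y_{ij}z_iz_j+v^2+\sum_h\ell_h(Y)^2=0 .$$
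Given the first equation, the second becomes
$$\sum_{i,j}(y_{ij}-z_iz_j)^2+\sum_h\ell_h(Y)^2=0 .$$
It holds exactly when $y_{ij}=z_iz_j$ for all $i,j$ and every $q_h(z)$ vanishes.

Finally, by [12] every recursively enumerable set is a projection of the integer zero set of a polynomial. Apply the constructions above to that polynomial. For a nonrecursive set of integers, specializing the coordinate that represents the set gives an undecidable family of systems with a fixed number of unknowns. ∎

## 3. Undecidable single equations

We write $[g,h]=g^{-1}h^{-1}gh$. Longer commutators are left-normed, and $\gamma_k(G)$ denotes the lower central series. In a group of class at most $c$, commutators of weight $c$ are multiplicative in each argument.

We use two standard facts.

**Finite width** (Stroud; see [17, Chapter 2]). If $G$ is finitely generated and abelian-by-nilpotent, every element of $\gamma_k(G)$ is a product of boundedly many elements $[g_1,\dots,g_k]^{\pm1}$. So there is a word $v_k$ without constants whose set of values in $G$ is exactly $\gamma_k(G)$. If $v_k$ is written in new unknowns, then
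$$w=1\text{ is solvable in }G/\gamma_k(G)\iff wv_k=1\text{ is solvable in }G. \tag{7}$$
Finite width is used in the same way for systems in [6, 7].

**Rational completions** (see [21, Chapter 8]). A finitely generated nilpotent group $G$ has a homomorphism $\iota:G\to G^{\mathbb Q}$ that is universal among homomorphisms to uniquely divisible nilpotent groups. Its kernel is the torsion subgroup of $G$. A subgroup has completion $G^{\mathbb Q}$ if and only if it has finite index.

The encoding of polynomials by commutators below goes back to Roman'kov [15]; see also [5, 19].

### 3.1. Proof of Theorem C

Let $\rho:G\to H=\mathbb Z^d\rtimes\langle s\rangle$ be the given surjection, where $s^{-1}ms=Am$ for $m\in\mathbb Z^d$. Put $T=A-I$.

If $T^3\ne0$, replace $\mathbb Z^d$ by $\mathbb Z^d/(\mathbb Z^d\cap T^4\mathbb Q^d)$. Since $T$ is nilpotent, $T^3$ remains nonzero. Thus there are two cases:

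* $T^3=0$ and $\operatorname{rank}T^2\ge3$, so that $H$ has class $c=3$;
* $T^4=0$ and $T^3\ne0$, so that $H$ has class $c=4$.

By (7) we may replace $G$ by $G/\gamma_{c+1}(G)$. So we assume that $G$ has class $c$.

Let $\varphi:G\to\mathbb Z$ be the composite of $\rho$ with the projection to $\langle s\rangle$, and choose $a\in G$ with $\varphi(a)=1$. For $b\in\ker\varphi$ and $g\in G$, we have $[b,g]\in\ker\varphi$ and
$$\rho([b,g])=(A^{\varphi(g)}-I)\rho(b),\qquad A^x-I=xT+\tbinom x2T^2+\tbinom x3T^3. \tag{8}$$
In the words below, $X_1,\dots,X_n$ are unknowns and $X_0$ stands for the constant $a$. Correspondingly, $x=(x_0,\dots,x_n)$ with $x_0=1$.

**Class 3.** Choose $b_1,b_2,b_3\in\ker\varphi$ such that the vectors $T^2\rho(b_k)$ are linearly independent. Given three quadratic equations, homogenize them to forms $Q_k=\sum_{i,j}q^{(k)}_{ij}x_ix_j$, and put
$$w=\prod_{k=1}^3\prod_{i,j}[b_k,X_i,X_j]^{q^{(k)}_{ij}} .$$
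For arbitrary values of the unknowns, let $x_i=\varphi(X_i)$. By (8),
$$\rho(w)=\sum_{k}Q_k(x)\,T^2\rho(b_k).$$
So a solution of $w=1$ gives a common zero of the $Q_k$ with $x_0=1$. Conversely, substituting $X_i=a^{x_i}$ gives $w=\prod_k[b_k,a,a]^{Q_k(x)}$. So such a zero gives a solution of $w=1$. Theorem A(1) finishes this case.

**Class 4.** Choose $b\in\ker\varphi$ with $T^3\rho(b)\ne0$. Then $T^2\rho(b)$ and $T^3\rho(b)$ are linearly independent. Put
$$h_1=[b,a],\qquad h_2=[h_1,a],\qquad h_3=[h_2,a].$$
These elements commute because $\gamma_5(G)=1$. Conjugation by $a$ sends them to $h_1h_2$, $h_2h_3$ and $h_3$ respectively. From $[b,a^{x+1}]=h_1\,a^{-1}[b,a^x]a$ we get, for every integer $x$,
$$[b,a^x]=h_1^xh_2^{\binom x2}h_3^{\binom x3}.$$
Therefore, for all integers $x,y,z$,
$$[b,a^x,a^y]=h_2^{xy}h_3^{xy(x+y-2)/2},\qquad [b,a^x,a^y,a^z]=h_3^{xyz}. \tag{9}$$

Given a quadratic and a cubic equation, homogenize them to forms $Q=\sum q_{ij}x_ix_j$ and $K$. Choose integers $r_{ijk}$ such that
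$$K-\sum_{i,j}q_{ij}x_ix_j(x_i+x_j-2x_0)=\sum_{i,j,k}r_{ijk}x_ix_jx_k,$$
and put
$$w=\prod_{i,j}[b,X_i,X_j]^{2q_{ij}}\prod_{i,j,k}[b,X_i,X_j,X_k]^{r_{ijk}} .$$
For arbitrary values of the unknowns, with $x_i=\varphi(X_i)$, formula (8) gives
$$\rho(w)=2Q(x)\,T^2\rho(b)+K(x)\,T^3\rho(b).$$
For $X_i=a^{x_i}$, formula (9) gives $w=h_2^{2Q(x)}h_3^{K(x)}$. Thus $w=1$ is solvable if and only if $Q=K=0$ has an integer solution with $x_0=1$. Apply Theorem A(3). ∎

### 3.2. Proof of Theorem B(2) and B(3)

Let $G$ have type $(c,r)$, and let $3\le e\le c$. Put
$$M=\bigl(\mathbb Q[t]/(t^e)\bigr)^{r-1},\qquad W=M\rtimes\mathbb Q,$$
where $x\in\mathbb Q$ acts as multiplication by $(1+t)^x$. The group $W$ is uniquely divisible and nilpotent of class $e$.

Map the first free generator of $N_{c,r}\le G$ to $1\in\mathbb Q$, and the others to the standard module basis of $M$. Since $G$ and $N_{c,r}$ have the same rational completion, this homomorphism extends to $\rho:G\to W$.

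The image $\rho(G)$ is finitely generated and nilpotent. Its projection to $\mathbb Q$ is $\frac1h\mathbb Z$ for some $h\ge1$. Its intersection with $M$ is finitely generated and spans $M$. Hence
$$\rho(G)\cong\mathbb Z^{e(r-1)}\rtimes_A\mathbb Z,\qquad A=(1+t)^{1/h}.$$
Here $T=A-I$ is $t$ times a unit of $\mathbb Q[t]/(t^e)$. For $e=4$ we have $T^3\ne0$. For $e=3$ we have $\operatorname{rank}T^2=r-1$. Theorem C now gives part 3.

For part 2, take $e=3$. Choose $\varphi$ and $a$ as in §3.1, and $b\in\ker\varphi$ with $T^2\rho(b)\ne0$. Consider the equation
$$[b,a,a]\,\prod_{i=1}^4[b,X_i,X_i]\cdot v_4=1 .$$
The image of its left side under $\rho$ is $(1+\sum_i\varphi(X_i)^2)\,T^2\rho(b)\ne0$. So it has no solution in $G$.

Given a finite quotient of order $m$, choose integers with $1+\sum_ix_i^2=m$, and put $X_i=a^{x_i}$. For a suitable value of $v_4$, the left side equals $[b,a,a]^m$. This is trivial in the quotient. ∎

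## 4. The local–global principle in class two

Let $\mathbb A=\mathbb Q\otimes\widehat{\mathbb Z}$ be the ring of finite adeles. Say that a system of polynomial equations over $\mathbb Q$ *has approximation* if its rational solutions are dense in its solutions over $\mathbb A$. This holds vacuously if there are no solutions over $\mathbb A$.

The property is preserved by each of the following operations:

* an invertible affine change of coordinates over $\mathbb Q$;
* adding unconstrained unknowns, since $\mathbb Q$ is dense in $\mathbb A$;
* adding an unknown together with an equation expressing it as a polynomial in the others.

We use the classical fact that $\mathrm{Sp}_{2h}(\mathbb Q)$ is dense in $\mathrm{Sp}_{2h}(\mathbb A)$ [13, Theorem 7.12]. Let $\omega$ be the standard symplectic form in dimension $2h$, with symplectic basis $e_1,f_1,\dots,e_h,f_h$.

**Lemma 3.** *For every alternating rational $d\times d$ matrix $(c_{ij})$, the system*
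$$\omega(y_i,y_j)=c_{ij}\qquad(1\le i<j\le d)$$
*in vectors $y_1,\dots,y_d$ of length $2h$ has approximation.*

*Proof.* After a rational linear change of the $y_i$, we may assume that $c_{2i-1,2i}=1$ for $i\le l$ and that all other entries above the diagonal vanish. If $l>h$ there are no adelic solutions, so assume $l\le h$.

Call a tuple *standard* if $y_{2i-1}=e_i$ and $y_{2i}=f_i$ for $i\le l$, and the remaining $y_j$ lie in the span of $e_{l+1},\dots,e_h$. Standard tuples are solutions, and they form an affine space defined over $\mathbb Q$.

Let $y$ be an adelic solution and $p$ a prime. Over $\mathbb Q_p$, the first $2l$ vectors form a symplectic basis of a nondegenerate subspace. The others span a totally isotropic subspace of its orthogonal complement. Extending to a symplectic basis gives $g_p\in\mathrm{Sp}_{2h}(\mathbb Q_p)$ such that $g_p^{-1}y$ is standard at $p$.

For almost all $p$ the vectors are $p$-integral, and then we can take $g_p\in\mathrm{Sp}_{2h}(\mathbb Z_p)$. Indeed, the first $2l$ vectors span a unimodular sublattice, which splits off orthogonally. The saturation of the span of the others is a totally isotropic direct summand of the complement. A basis of such a summand extends to a symplectic basis over $\mathbb Z_p$.

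Thus $y=gy^0$ with $g\in\mathrm{Sp}_{2h}(\mathbb A)$ and $y^0$ a standard adelic tuple. Approximate $g$ by a rational symplectic matrix, and $y^0$ by a rational standard tuple. Their product is a rational solution close to $y$. ∎

Let $V=\mathbb Q^r$. The rational completion of $N_{2,r}$ is $\mathfrak n=V\oplus\Lambda^2V$, with multiplication
$$(v,u)*(v',u')=\bigl(v+v',\ u+u'+\tfrac12v\wedge v'\bigr).$$

**Lemma 4.** *Every single equation over the group $(\mathfrak n,*)$, written in coordinates, has approximation.*

*Proof.* Write the unknowns as $(v_i,u_i)$. Multiplying out gives
$$\sum_i\varepsilon_iv_i=\alpha,\qquad \sum_i\varepsilon_iu_i+\sum_{i<j}a_{ij}\,v_i\wedge v_j+\sum_iv_i\wedge b_i=\beta,$$
with constants $\varepsilon_i\in\mathbb Z$, $a_{ij}\in\mathbb Q$, $\alpha,b_i\in V$ and $\beta\in\Lambda^2V$.

If some $\varepsilon_i\ne0$, these equations express $v_i$, and then $u_i$, as polynomials in the other unknowns, and we are done. Otherwise we may assume $\alpha=0$, and the $u_i$ are unconstrained.

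A rational linear change of the vectors $v_i$ puts the alternating matrix determined by the $a_{ij}$ in standard form. The quadratic part becomes $\sum_{i\le h}p_i\wedge q_i$. Linear terms in the $p_i$ and $q_i$ can be removed by translation, because
$$p\wedge q+p\wedge b+q\wedge b'=(p-b')\wedge(q+b)+b'\wedge b .$$
The equation now reads
$$\sum_{i=1}^hp_i\wedge q_i+\sum_jz_j\wedge d_j=\eta,$$
with unknowns $p_i,q_i,z_j\in V$ and constants $d_j\in V$, $\eta\in\Lambda^2V$.

Let $B$ be the span of the $d_j$, and choose a complement $V'$ to $B$ in $V$. Then $\Lambda^2V=(V\wedge B)\oplus\Lambda^2V'$. The linear map $(z_j)\mapsto\sum_jz_j\wedge d_j$ has image $V\wedge B$. After a linear change of the coordinates of $(z_j)$, the $V\wedge B$ component of the equation therefore just expresses some of these coordinates as polynomials in the $p_i$ and $q_i$.

What remains is
$$\sum_{i=1}^hp_i'\wedge q_i'=\eta'\quad\text{in }\Lambda^2V',$$
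where primes denote projections. Fix a basis of $V'$, and let $y_k$ be the vector of $k$-th coordinates of $p_1',q_1',\dots,p_h',q_h'$. The $(k,l)$ coefficient of the left side is $\omega(y_k,y_l)$. So Lemma 3 applies. ∎

**Proof of Theorem B(1).** Let $G$ have type $(2,r)$, and let $\iota:G\to\mathfrak n$ be its rational completion. Choose full lattices $\Gamma_1\subset V$ and $\Gamma_2\subset\Lambda^2V$ such that $\frac12\Gamma_1\wedge\Gamma_1\subset\Gamma_2$ and such that $\Gamma=\Gamma_1\oplus\Gamma_2$ contains the images of a finite generating set of $G$. Then $\Gamma$ is a finitely generated subgroup of $\mathfrak n$, and it contains $\iota(G)$ with finite index.

For $m\ge1$ and $x\in\Gamma$, the multiplication formula gives
$$x*m\Gamma=x+m\Gamma=m\Gamma*x. \tag{10}$$
Hence $m\Gamma$ is a normal subgroup of finite index in $\Gamma$. It consists of the $m$-th powers in $\Gamma$.

Choose a torsion-free normal subgroup $K$ of finite index in $G$. Since $\iota(K)$ has finite index in $\Gamma$, there is an $m\ge1$ with $m\Gamma\subset\iota(K)$.

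Suppose $w(X_1,\dots,X_n)=1$ is solvable in every finite quotient of $G$. For each $j$, choose $g^{(j)}\in G^n$ with
$$w(g^{(j)})\in K\cap\iota^{-1}(j!\,\Gamma).$$
Put $\widehat\Gamma=\Gamma\otimes\widehat{\mathbb Z}$, a compact open subset of $\mathfrak n\otimes\mathbb A$. A subsequence of $\iota(g^{(j)})$ converges to some $\xi\in\widehat\Gamma^n$. By continuity, $\xi$ is an adelic solution of the equation obtained by applying $\iota$ to the constants of $w$.

By Lemma 4, that equation has a rational solution $x\in\xi+m\widehat\Gamma^n$. For large $j$ in the subsequence,
$$x-\iota(g^{(j)})\in\mathfrak n^n\cap m\widehat\Gamma^n=m\Gamma^n .$$
By (10) and the choice of $m$, we can write $x=\iota(g)$ with $g_i\in g_i^{(j)}K$ for every $i$. Then $w(g)\in K$, because $w(g^{(j)})\in K$. Also $w(g)\in\ker\iota$, so $w(g)$ has finite order. As $K$ is torsion-free, $w(g)=1$. The converse implication is trivial.

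To decide an equation, run two searches in parallel: one for a solution in $G$, and one for a finite quotient in which there is no solution. Both are effective, since $G$ is finitely presented and has decidable word problem. Exactly one of them terminates. ∎

## 5. The endomorphism problem

**Proof of Theorem D.** Write $u\in N_{c,r}$ as a word in the free generators. An endomorphism sending $u$ to $g$ is the same thing as a solution of $u(X_1,\dots,X_r)=g$. So the case $c\le2$ follows from Theorem B(1), the abelian case being linear algebra.

For $c\ge3$ we must encode three quadratic equations with no constants on the left side. Let $N=N_{3,7}$ have free generators $a_1,a_2,a_3,b_1,\dots,b_4$. Given forms $Q_k=\sum_{i,j=0}^nq^{(k)}_{ij}x_ix_j$ for $k=1,2,3$, consider
$$[Y_1,Y_2][Y_3,Y_4]\,[X_0,Z_1,Z_2]\prod_{k=1}^3\prod_{i,j}[Y_k,X_i,X_j]^{q^{(k)}_{ij}}=[b_1,b_2][b_3,b_4]\,[a_1,a_2,a_3]. \tag{11}$$
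All capital letters, including $X_0$, are now unknowns. We claim that (11) is solvable in $N$ if and only if the $Q_k$ have a common integer zero with $x_0=1$.

Given such a zero, take $Y_k=b_k$, $X_i=a_1^{x_i}$, $Z_1=a_2$ and $Z_2=a_3$. Conversely, suppose we have a solution of (11).

*Step 1.* Let $y_k$ be the image of $Y_k$ in $N/\gamma_2(N)=\mathbb Z^7$. Modulo $\gamma_3(N)$, equation (11) says
$$y_1\wedge y_2+y_3\wedge y_4=b_1\wedge b_2+b_3\wedge b_4 .$$
Squaring in the exterior algebra gives $y_1\wedge\dots\wedge y_4=b_1\wedge\dots\wedge b_4$. So the $y_k$ are linearly independent and lie in the span of $b_1,\dots,b_4$.

*Step 2.* Map $N$ onto $N_{3,3}$ by killing $b_1,\dots,b_4$. By Step 1, each $Y_k$ maps into the commutator subgroup. So (11) becomes $[X_0,Z_1,Z_2]=[a_1,a_2,a_3]$ in $N_{3,3}$.

We show that the images of $X_0,Z_1,Z_2$ form a basis of the abelianization $\mathbb Z^3$. Otherwise, for some prime $p$, a nonzero homomorphism $\theta:\mathbb Z^3\to\mathbb F_p$ vanishes on all three. View $\gamma_3(N_{3,3})$ as the degree-three part of the free Lie ring, inside $(\mathbb Z^3)^{\otimes3}$, and apply $\theta$ to the first tensor factor. The left side becomes zero. The right side becomes
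$$\theta(a_1)\,a_2\otimes a_3-\theta(a_2)\,a_1\otimes a_3-\theta(a_3)\,(a_1\otimes a_2-a_2\otimes a_1),$$
which is nonzero. This is a contradiction.

Consequently there is a homomorphism $\varphi:N\to\mathbb Z$ with $\varphi(X_0)=1$ that kills $Z_1$, $Z_2$ and every $b_k$. By Step 1 it also kills every $Y_k$.

*Step 3.* Let $M=(\mathbb Z[t]/(t^3))^4$, and let $s$ act on $M$ as $1+t$. Define $\rho:N\to M\rtimes\langle s\rangle$ by sending $b_1,\dots,b_4$ to the standard module basis and $a_i$ to $s^{\varphi(a_i)}$.

The images of the $Y_k$, $Z_1$ and $Z_2$ lie in the abelian normal subgroup $M$. So $\rho$ kills the first three commutators on the left of (11). It also kills the right side. With $x_i=\varphi(X_i)$, formula (8) gives
$$\sum_{k=1}^3Q_k(x)\,t^2\rho(Y_k)=0 .$$
Modulo $tM$, the element $\rho(Y_k)$ is the vector $y_k$. These vectors are independent, so every $Q_k(x)$ vanishes. Since $x_0=1$, the claim follows.

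Now fix $c\ge3$. By Theorem A, solvability of (11) is undecidable for some fixed $n$. Multiply its left side by the word $v_4$ for $N_{c,7}$. By (7), we obtain an undecidable family of equations $u=g$ over $N_{c,7}$, where $u$ has no constants and involves at most some fixed number $r_0\ge7$ of unknowns.

For $r\ge r_0$, the group $N_{c,7}$ is a retract of $N_{c,r}$. So these equations are solvable in one group exactly when they are solvable in the other. Each is an instance of the endomorphism problem in $N_{c,r}$. ∎

## 6. The remaining cases

By Siegel's theorem and Theorem A, the least number of quadratic equations for which integer solvability is undecidable is either 2 or 3.

Among free nilpotent groups of finite rank, the single-equation problem remains open only for $N_{3,2}$ and $N_{3,3}$. The class 3 argument of §3.1, with two elements $b_1,b_2$, encodes any two quadratic equations in one equation over $N_{3,3}$. An algorithm for that group would therefore decide pairs of quadratic Diophantine equations. Earlier work on equations in class 2, from the viewpoint of unification, can be found in [2].
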